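\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Teff}{T_{\rm eff}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ro}{\rho^{\circ}}

\begin{document}
\title{The effective temperature of aging spherical pure $p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Langevin dynamics of the spherical pure $p$-spin model from a
uniform initial state, letting first the dimension and then the time go to
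infinity. For every $p\geq3$ and every positive temperature $T$ below the
dynamical transition, we prove the modified fluctuation-dissipation relation
predicted by Cugliandolo and Kurchan. At correlations above an explicit value
$q$, the system responds as in equilibrium at temperature $T$. Below $q$, it
responds as in equilibrium at a single higher temperature, whose inverse is
the slope of the complexity at the threshold energy on the sphere of radius
$\sqrt{qN}$. No ansatz or monotonicity is assumed.
\end{abstract}
\maketitle

\section{Introduction}

Fix $p\geq3$. The spherical pure $p$-spin model is the random function
\[
H_N(\bs)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p=1}^NJ_{i_1,\dots,i_p}
\sigma_{i_1}\cdots\sigma_{i_p},\qquad \bs\in\mathbb{R}^N,\quad\|\bs\|^2=N,
\]
with independent standard Gaussian coefficients. Auffinger, Ben Arous and
\v{C}ern\'y \cite{ABC} showed that the mean number of critical points with
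$H_N\leq Nu$ is $e^{N\Theta_p(u)+o(N)}$, where
\[
\Theta_p(u)=\frac12\log(p-1)-\frac{p-2}{4(p-1)}u^2\quad\text{for }
u\in[-E_\infty,0],\qquad E_\infty=2\sqrt{\frac{p-1}{p}}.
\]
The threshold $-E_\infty$ separates the energies dominated by minima from
those dominated by saddles. The complexity $\Theta_p$ also describes a typical
sample. This was proved by Subag \cite{Sub17} between the ground state and the
threshold, and by Subag and Zeitouni \cite{SZ} above the threshold for
$p\geq32$.

A main reason for counting these points is the belief that the complexity at
the threshold governs the relaxation of a glass. Consider the Langevin dynamics
at temperature $T>0$,
\begin{equation}\label{eq:SDE}
d\bs_t=-\nabla H_N(\bs_t)\,dt-T\tfrac{N-1}{N}\bs_t\,dt
+\sqrt{2T}\,\Pi_{\bs_t}d\mathbf{B}_t .
\end{equation}
Here $\nabla$ is the spherical gradient, $\Pi_{\bs}$ is the projection onto
$\bs^\perp$, and $\bs_0$ is uniform and independent of $H_N$. Set
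$\xi(r)=r^p$. For fixed $s\leq t$, in probability as $N\to\infty$,
\begin{equation}\label{eq:limit}
\frac{\bs_t\cdot\bs_s}{N}\to C(t,s),\qquad
\frac{\bs_t\cdot\mathbf{B}_s}{N\sqrt{2T}}\to\int_0^sR(t,u)\,du,\qquad
\frac{H_N(\bs_t)}{N}\to-E(t).
\end{equation}
The \emph{correlation} $C$ is symmetric with $C(t,t)=1$. The \emph{response}
$R$ satisfies $R(t,t)=1$ and $R(s,t)=0$ for $s<t$. With
\[
M(t,u)=\xi''(C(t,u))R(t,u),\qquad E(t)=\int_0^t\xi'(C(t,u))R(t,u)\,du,\qquad
\mu(t)=T+pE(t),
\]
they are the unique solution, for $t\geq s$, of
\begin{align}
\partial_tR(t,s)&=-\mu(t)R(t,s)+\int_s^tM(t,u)R(u,s)\,du,\label{eq:R}\\
\partial_tC(t,s)&=-\mu(t)C(t,s)+\int_0^tM(t,u)C(u,s)\,du
+\int_0^s\xi'(C(t,u))R(s,u)\,du,\label{eq:C}
\end{align}
and $0\leq C\leq1$, $R\geq0$. These equations were derived in \cite{CHS,CK}.
The statements above are proved, up to a linear change of time, in
\cite[Theorem 1.2]{BDG06} and \cite[Proposition 1.1]{DGM} for a soft spherical
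constraint and its limit; see \cite{DS} for the energy, and \cite{Sel} for the
passage to \eqref{eq:SDE}.

In equilibrium, the fluctuation-dissipation theorem gives
$TR(t,u)=\partial_uC(t,u)$. Cugliandolo and Kurchan \cite{CK} predicted how
this identity fails below the dynamical temperature $T_d$, given by
\[
T_d^2=\max_{r\in[0,1]}p\,r^{p-2}(1-r).
\]
Let $q$ be the largest solution in $(0,1)$ of $\xi''(q)(1-q)^2=T^2$. The
prediction is that at late times the identity persists when $C(t,u)>q$, and
that when $C(t,u)<q$ it holds with $T$ replaced by an \emph{effective
temperature} $\Teff>T$, where
\begin{equation}\label{eq:Teff}
\frac1{\Teff}=\frac{(p-2)(1-q)}{qT}=q^{-p/2}\,\Theta_p'(-E_\infty).
\end{equation}
By homogeneity, the last expression is the slope, at its threshold, of the
complexity of $H_N$ on the sphere of radius $\sqrt{qN}$. Our main result
confirms the prediction.

\begin{thm}\label{thm:main}
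Let $p\geq3$ and $0<T<T_d$. For every continuous $g:[0,1]\to\mathbb{R}$,
\begin{equation}\label{eq:main}
\lim_{t\to\infty}\int_0^tg(C(t,u))R(t,u)\,du
=\frac1T\int_q^1g(r)\,dr+\frac1{\Teff}\int_0^qg(r)\,dr.
\end{equation}
Moreover, correlations between well separated times multiply, in the sense that
\begin{equation}\label{eq:product}
\lim_{L\to\infty}\limsup_{t\to\infty}\int_0^{t-L}\!\!\int_0^{(u-L)_+}
\Big|\frac{C(t,s)}q-\frac{C(t,u)}q\,\frac{C(u,s)}q\Big|
R(t,u)R(u,s)\,ds\,du=0.
\end{equation}
\end{thm}

The choice $g=\xi'$ gives the limit of the energy, which sees only one moment
of the measure in \eqref{eq:main}. The theorem identifies the whole measure,
and thereby shows that the aging regime has a single temperature. Equation
\eqref{eq:product} is a form of the predicted scaling
$C(t,s)\approx q\,h(s)/h(t)$, for times sampled according to the response. We
do not prove this scaling for all pairs of times, nor that $C$ is monotone, and
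we do not identify $h$. The endpoints $T=0$ and $T=T_d$ are not treated.

The relation is usually displayed by plotting the integrated response against
the correlation. Theorem~\ref{thm:main} shows that the plot tends to a broken
line.

\begin{cor}\label{cor:main}
Let $p\geq3$ and $0<T<T_d$. Uniformly in $r\in[0,1]$,
\[
\lim_{t\to\infty}\int_0^tR(t,u)\ind\{C(t,u)\geq r\}\,du
=\frac{1-\max(r,q)}T+\frac{(q-r)_+}{\Teff}.
\]
In particular, the susceptibility $\int_0^tR(t,u)\,du$ converges to
$(p-1)(1-q)/T$.
\end{cor}

We close the introduction with related work. The thermodynamic meaning of
$\Teff$ was developed in \cite{CKP}, its link with the complexity in
\cite{Mon,FV}, and the link between fluctuation-dissipation ratios and statics
in \cite{FMPP}. On the rigorous side, Ben Arous, Dembo and Guionnet
\cite{BDG01} proved aging for $p=2$, where the equations are explicitly
solvable. Dembo, Guionnet and Mazza \cite{DGM} proved the equilibrium relation
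at sufficiently high temperature, and Guionnet and Mazza \cite{GM} studied
\eqref{eq:R} for a prescribed $C$. Ben Arous, Gheissari and Jagannath
\cite{BGJ} bounded the energy by differential inequalities, and Sellke
\cite{Sel} proved that it reaches $-E_\infty$ in the limit $T\to0$. Dembo and
Subag \cite{DS} treat Gibbs initial states, and Auffinger and Biswas \cite{AB}
treat non-reciprocally coupled systems. To our knowledge, \eqref{eq:main} has
not been proved for any $p\geq3$. For mixed models the picture is expected to be
different \cite{FFR,FZ,LCLR}.

Several ingredients of the proof come from earlier work. Lemma~\ref{lem:FDT} is
the entropy production bound of Cugliandolo, Dean and Kurchan \cite{CDK}.
Expansions of iterative algorithms over trees appear in \cite{BLM,JP}. The
inequality in Lemma~\ref{lem:max} is a Hilbert space counterpart of the fact
that $E_\infty$ is the algorithmic threshold \cite{Sub21,EMS,HS}. The
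projections $Q_s$ below encode two copies of the dynamics that separate at time
$s$, a device used in \cite{BBM}. The stationary equation behind
Section~\ref{sec:pflocal} was analyzed in \cite{DGM}.

\section{Proofs}

In Section~\ref{sec:trees} we write $C$ as the Gram kernel of a path $x_t$ in a
Hilbert space. The energy is then a fixed polynomial of $x_t$, and we show in
Section~\ref{sec:max} that the near-maximizers of this polynomial are arranged
like the points of a tree. In Section~\ref{sec:local} we prove that local time
averages of $x_t$ are near-maximizers, with an error that is polynomial in the
local entropy production. Section~\ref{sec:mass} bounds the response at time
$t$ to earlier times. These bounds would give the theorem if the response were
carried by ancestors of the current state. It could, however, be carried by
very many side branches that were visited and abandoned. This is the main
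difficulty, and it is resolved in Section~\ref{sec:branches}: side branches can
only be sustained by side branches of their own, and their number would have to
grow doubly exponentially. Theorem~\ref{thm:main} and Corollary~\ref{cor:main}
are deduced in Sections~\ref{sec:pfmain} and~\ref{sec:pfcor}.

Throughout,
\[
d=p-1,\qquad\kappa=p-2,\qquad\chi_0=\frac{1-q}T=\xi''(q)^{-1/2}.
\]
The constants $K$ (large) and $\gamma>0$ (small) depend only on $p$ and $T$ and
may change from line to line, and $X\lesssim Y$ means $X\leq KY$. For vectors,
$O(\cdot)$ refers to the norm. Set
\[
\cA_sf(t)=f'(t)+\mu(t)f(t)-\int_s^tM(t,u)f(u)\,du.
\]
By \eqref{eq:R}, $R$ is the fundamental solution of this operator, that is,
\begin{equation}\label{eq:duhamel}
f(t)=R(t,s)f(s)+\int_s^tR(t,u)\cA_sf(u)\,du .
\end{equation}

\subsection{A representation by trees}\label{sec:trees}

Let $\Omega_0=\{*\}\sqcup[0,\infty)$, with a unit atom at $*$ and Lebesgue
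measure on $[0,\infty)$. Let $\Omega$ be the set of finite rooted ordered
$d$-ary trees with leaves labeled by $\Omega_0$. It carries the product measure
on the labels of each shape, so $\Omega=\Omega_0\sqcup\Omega^d$ as measure
spaces. We work in $L^2(\Omega)$.

Let $[y_1,\dots,y_d]$ be the function equal to $\prod_iy_i(\mathfrak t_i)$ at
$(\mathfrak t_1,\dots,\mathfrak t_d)\in\Omega^d$ and to zero on $\Omega_0$.
Write $[y]=[y,\dots,y]$, so that $\ip{[y]}{[y']}=\ip y{y'}^d$. Let $P_n$ be
multiplication by the indicator of the trees of height at most $n$, with
$P_{-1}=0$, and let $\Delta_n=P_n-P_{n-1}$. Let $Q_s$ be multiplication by the
indicator of the trees with all labels in $\{*\}\sqcup[0,s]$. Then
\[
P_{n+1}[y]=[P_ny],\qquad Q_s[y]=[Q_sy].
\]
Define $x_t\geq0$, recursively in the height, by $x_t(*)=R(t,0)$, by
$x_t(u)=\sqrt{2T}R(t,u)$ for $u\in[0,\infty)$, and by
\begin{equation}\label{eq:x}
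x_t=\sqrt p\int_0^tR(t,u)[x_u]\,du\qquad\text{on }\Omega^d.
\end{equation}
Note that $Q_sx_u=x_u$ for $u\leq s$.

\begin{lem}\label{lem:gram}
We have $\ip{x_t}{x_s}=C(t,s)$ and $E(t)=\sqrt p\,\ip{x_t}{[x_t]}$.
\end{lem}

\begin{proof}
For a kernel $F$, define
\[
\Gamma F(t,s)=R(t,0)R(s,0)+2T\int_0^{t\wedge s}\!R(t,u)R(s,u)\,du
+\int_0^t\!\int_0^sR(t,u)R(s,v)\xi'(F(u,v))\,dv\,du.
\]
By \eqref{eq:R}, the symmetric kernel $F=\Gamma C$ satisfies $F(0,0)=1$ and,
for $t\geq s$,
\[
\cA_0F(\cdot,s)(t)=\int_0^s\xi'(C(t,v))R(s,v)\,dv,\qquad
\frac d{dt}F(t,t)=2\,\partial_tF(t,s)\big|_{s=t}+2T.
\]
By \eqref{eq:C} and the definition of $\mu$, so does $C$. These equations are
linear in $F$, and Gronwall's lemma gives $\Gamma C=C$. The kernels
$C_n(t,s)=\ip{P_nx_t}{P_nx_s}$ satisfy $C_{n+1}=\Gamma C_n$. Since $\Gamma$ is
monotone, they increase to a fixed point between $0$ and $C$, which equals $C$
by Gronwall's lemma again. The formula for $E$ follows from \eqref{eq:x}.
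\end{proof}

In particular $T\leq\mu\leq K$. Since $\partial_tC\geq-\mu C$, it follows that
$\|x_t-x_s\|^2\lesssim|t-s|$.

\subsection{Near-maximizers}\label{sec:max}

For a unit vector $y$, put $m_n=\|P_ny\|^2$. For $r\in(0,1)$, let
$y(r)=P_ny$, where $n$ is the first index with $m_n\geq r^2$. Set $y(0)=0$,
$y(1)=y$ and $\hat y(r)=y(r)/\|y(r)\|$. We think of the vectors $\hat y(r)$ as
the \emph{ancestors} of $y$. Let $W(m)=\sqrt d\,m^{\kappa/2}$ and
$e_*=\int_0^1W=E_\infty/\sqrt p$. A \emph{$\delta$-maximizer} is a unit vector
$y\geq0$ with $\ip y{[y]}\geq e_*-\delta$.

\begin{lem}\label{lem:max}
Every unit vector satisfies $\ip y{[y]}\leq e_*$. If $y$ is a
$\delta$-maximizer, then $m_n-m_{n-1}\lesssim\delta^\gamma$ for all $n$, and
\begin{align}
[y]&=\sum_nW(m_n)\Delta_ny+O(\delta^\gamma),\label{eq:stat1}\\
\sqrt d\,y&=[y]+\kappa\int_0^1[\hat y(r)]\,dr+O(\delta^\gamma).\label{eq:stat2}
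\end{align}
\end{lem}

\begin{proof}
Write $W_n=W(m_n)$ and $z_n=\Delta_{n+1}[y]$. Then
$\|z_n\|^2=m_n^d-m_{n-1}^d=\int_{m_{n-1}}^{m_n}W^2$. If $m_n=0$ then $z_n=0$.
Otherwise,
\begin{align*}
2\ip{\Delta_{n+1}y}{z_n}&=W_n(m_{n+1}-m_n)+\frac{\|z_n\|^2}{W_n}
-\frac{\|W_n\Delta_{n+1}y-z_n\|^2}{W_n},
\end{align*}
and $\|z_n\|^2/W_n\leq\int_{m_{n-1}}^{m_n}W$. Summing over $n$, and using
$W_n\leq\sqrt d$, we obtain
\[
2\big(e_*-\ip y{[y]}\big)\geq\sum_{n\geq-1}\int_{m_n}^{m_{n+1}}(W-W_n)
+\frac1{\sqrt d}\Big\|[y]-\sum_{n\geq0}W_n\Delta_{n+1}y\Big\|^2 .
\]
This proves the inequality and the bound on the increments. It also proves
\eqref{eq:stat1}, since $W_{n+1}-W_n\lesssim\delta^\gamma$.

Applying $P_n$ to \eqref{eq:stat1} gives
$[y(r)]=\sum_{m_n\leq r^2}W_n\Delta_ny+O(\delta^\gamma)$. Multiply by
$\kappa r^{-d}$, integrate over $r\in[r_1,1]$ and add \eqref{eq:stat1}. The
coefficient of $\Delta_ny$ becomes $W_n\max(m_n,r_1^2)^{-\kappa/2}$, which lies
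in $[0,\sqrt d]$ and equals $\sqrt d$ when $m_n\geq r_1^2$. Taking $r_1$ to be a
small power of $\delta$ gives \eqref{eq:stat2}.
\end{proof}

We record three consequences for a $\delta$-maximizer $y$. First,
$\|y(r)\|=r+O(\delta^\gamma)$. Second, by \eqref{eq:stat1},
$\ip{y(r)}{[y(r)]}=e_*r^p+O(\delta^\gamma)$, so $\hat y(r)$ is an
$O(\delta^\gamma r^{-p})$-maximizer. Third, by \eqref{eq:x} and
\eqref{eq:stat1}, for all $t$ and $r$,
\begin{equation}\label{eq:tip}
\int_0^tR(t,u)\big(\ip{x_u}y^d-\ip{x_u}{y(r)}^d\big)du
=\frac{\ip{x_t}{[y]-[y(r)]}}{\sqrt p}
\lesssim\ip{x_t}{y-y(r)}+\delta^\gamma .
\end{equation}

\begin{lem}\label{lem:two}
If $y$ and $y'$ are $\delta$-maximizers, there are $a,b\in[0,1]$ such that, for
all $r,r'\in[0,1]$,
\begin{equation}\label{eq:two}
\ip{y(r)}{y'(r')}=ab\min\Big\{1,\frac{r^2}{a^2},\frac{r'^2}{b^2}\Big\}
+O(\delta^\gamma),
\end{equation}
where the main term is read as $0$ if $ab=0$.
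\end{lem}

\begin{proof}
Let $c=\ip y{y'}$ and $c_n=\ip{P_ny}{y'}$. As $y,y'\geq0$, the sequence $c_n$
increases to $c$, and hence $c^d\leq d\sum_nc_n^\kappa(c_n-c_{n-1})$. Computing
$c^d=\ip{[y]}{[y']}$ from \eqref{eq:stat1}, we find
\[
\sum_n\big((m_nm_n')^{\kappa/2}-c_n^\kappa\big)(c_n-c_{n-1})\leq\eta^2,
\qquad\eta:=K\delta^\gamma,
\]
and all terms are nonnegative. If $c\leq\eta$, take $a=b=0$. Otherwise there is
$k$ with $c_k\geq c-\eta$ and $(m_km_k')^{\kappa/2}-c_k^\kappa\leq\eta$. Take
$a=\sqrt{m_k}$ and $b=\sqrt{m_k'}$. Then
$\|bP_ky-aP_ky'\|^2=2ab(ab-c_k)\lesssim\delta^\gamma$. Pairing this vector with
$P_ny$ for $n\leq k$, and using $c_k\leq c_n\leq c$ for $n>k$, gives
$c_n=ab\min(1,m_n/a^2)+O(\delta^\gamma)$ for all $n$. The same holds with $m_n'$
and $b$ in place of $m_n$ and $a$. Finally,
$\ip{P_ny}{P_{n'}y'}=\min(c_n,c_{n'})$.
\end{proof}

We call $(a,b)$ the \emph{coordinates of $y'$ relative to $y$}, and fix one
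choice for each pair. By \eqref{eq:two},
\begin{equation}\label{eq:common}
b\,y(ar)=a\,y'(br)+O(\delta^\gamma),\qquad r\in[0,1].
\end{equation}
Thus $\hat y(a)\approx\hat y'(b)$ is the last common ancestor. If $b=1$, then
$y'$ is an ancestor of $y$, and if $b<1$, it lies on a side branch. When $ab$ is
not too small, the coordinates are stably determined by the function
$r\mapsto\ip{y(r)}{y'}$, since its value at $1$ is $ab+O(\delta^\gamma)$ and its
integral is $ab(1-2a/3)+O(\delta^\gamma)$.

\subsection{Local equilibrium}\label{sec:local}

The following lemma, proved in Appendix~\ref{sec:entropy}, is the only place
where we return to finite $N$.

\begin{lem}\label{lem:FDT}
There is a measure $\cI$ on $[0,\infty)$, of total mass at most $K$, such that
for $s\leq s'\leq t$,
\[
\int_s^{s'}\big|\partial_uC(t,u)-TR(t,u)\big|\,du+|\mu(s')-\mu(s)|
\lesssim\big((s'-s)\,\cI([s,s'])\big)^{1/2}.
\]
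\end{lem}

Let $A=A(p,T)$ be a large constant, fixed in Section~\ref{sec:pflocal}. For an
integer $L$, call $t$ \emph{$L$-good} if
\[
t\geq L^A\qquad\text{and}\qquad\cI([t-L^A,t+L^A])\leq L^{-3A},
\]
and \emph{$L$-bad} otherwise. The condition becomes stronger as $L$ grows. For
each $L$, all sufficiently late times are $L$-good, and the $L$-bad times are
covered by $KL^{4A}$ unit intervals. For large $t$, let $L(t)$ be the largest
$L$ for which $t$ is $L$-good. Let $y_t$ be the average of $x_u$ over
$u\in[\lfloor t\rfloor-L(t),\lfloor t\rfloor]$, normalized to have unit length.

\begin{prop}\label{prop:local}
Let $L\geq K$, and let $t$ be $L$-good. Then $y_t$ is an
$O(L^{-\gamma})$-maximizer, and
\begin{gather}
|C(u,v)-q|\lesssim(1+|u-v|)^{-\gamma}\qquad\text{for }u,v\in[t-2L,t+2L],
\label{eq:plateau}\\
Q_{t-L}x_t=\sqrt q\,y_t+O(L^{-\gamma}),\label{eq:fresh}\\
\int_{t-L}^tR(t,u)\,du=\chi_0+O(L^{-\gamma}),\qquad
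\int_{t-L}^tM(t,u)\,du=\mu(t)-\frac1{\chi_0}+O(L^{-\gamma}).\label{eq:fast}
\end{gather}
If $v$ is also $L$-good, then for all $n$,
\begin{equation}\label{eq:slow}
\ip{x_t}{P_ny_v}=\sqrt q\,\ip{y_t}{P_ny_v}+O(L^{-\gamma}).
\end{equation}
\end{prop}

Every $u\in[t-L,t]$ is $\lfloor L/2\rfloor$-good and, by \eqref{eq:plateau},
satisfies $y_u=y_t+O(L^{-\gamma})$. Hence \eqref{eq:slow} remains true with
$x_u$ in place of $x_t$. By \eqref{eq:fresh} and \eqref{eq:slow}, we also have
\begin{equation}\label{eq:old}
C(t,u)=q\ip{y_t}{y_u}+O(L^{-\gamma})\qquad\text{for $L$-good }u\leq t-L.
\end{equation}

\subsubsection{Proof of Proposition~\ref{prop:local}}\label{sec:pflocal}

Set $\xi'(r)=0$ for $r<0$, and define
\[
\Phi(r)=\frac T{1-r}+\frac{p-\xi'(r)}T,\qquad
k(r)=\mu(t)+\frac{\xi'(r)-p}T,\qquad\Psi(r)=T-(1-r)k(r),
\]
so that $\Psi(r)=(1-r)(\Phi(r)-\mu(t))$. On $(0,1)$, $\Phi'$ has the sign of
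$T^2-\xi''(r)(1-r)^2$, and $\xi''(r)(1-r)^2$ is strictly log-concave. The
assumption $T<T_d$ means that $\Phi(r)<\Phi(0)$ for some $r\in(0,1)$. Therefore
$q$ is the unique minimizer of $\Phi$ on $[0,1)$, $\Phi''(q)>0$, and $\Phi'>0$
on $(q,1)$. For some $r_0>0$ it follows that
\begin{equation}\label{eq:Phi}
(1-r)(\Phi(r)-\Phi(q))\gtrsim(r-q)^2,\qquad-r_0\leq r<1.
\end{equation}
Let $q_1\in[q,1)$ solve $\Phi(q_1)=\max\{\mu(t),\Phi(q)\}$. It is bounded away
from $1$, and
\begin{equation}\label{eq:Psi}
\Psi(r)\gtrsim(r-q_1)^2,\qquad q_1\leq r\leq1.
\end{equation}
Put $\eta=L^{-A}$ and $\chi(u,s)=\int_s^uR(u,v)\,dv$. In Steps 1 and 2, all
times lie in $[t-L^A,t+L^A]$. There, Lemma~\ref{lem:FDT} gives
\begin{equation}\label{eq:FDTloc}
T\chi(u,s)=1-C(u,s)+O(\eta),\qquad
\mu(u)-\int_s^uM(u,v)\,dv=k(C(u,s))+O(\eta).
\end{equation}

\emph{Step 1: the plateau.} For a decreasing $C^1$ function
$c:[0,\ell_1]\to[-1,1]$, let
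\[
\cK c(\ell)=-c'(\ell)+k(c(\ell))(1-c(0))-\int_0^\ell k(c(\ell-v))c'(v)\,dv.
\]
We use the following comparison principle, valid for lags $u-s\leq\ell_1$. If
$c(0)=1$ and $\cK c\leq T-K\eta$, then $C(u,s)\leq c(u-s)+O(\eta)$. If
$\cK c\geq T+K\eta$, then $C(u,s)\geq c(u-s)-O(\eta)$.

To prove the first claim, let $f(u)=1-c(u-s)$, and suppose that
$T\chi(u,s)\geq f(u)-\eta$ for all pairs with lag at most $\ell_2$. Then
$C\leq c+O(\eta)$ at these lags. Integrating by parts and using
\eqref{eq:FDTloc} and the monotonicity of $k$, we get
$\cA_sf\leq\cK c+O(\eta)\leq T$. By \eqref{eq:duhamel}, $T\chi(u,s)\geq f(u)$,
which improves on the supposition. By continuity, $\ell_2$ can be increased from
$0$ to $\ell_1$. The second claim is proved by reversing the inequalities.

For $\gamma_0\in(0,\frac14]$ and $\theta\in[0,1]$, take
\[
h(\ell)=(1+\ell)^{-\gamma_0},\qquad c=q_1+(1-q_1)h-\theta(h^{-1}-1),\qquad
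\varpi=h+\theta h^{-1}.
\]
For $v\leq\ell$ we have
$|c'(v)|\leq\gamma_0\varpi(\ell)(1+\ell)^{\gamma_0}(1+v)^{-1-\gamma_0}$. The
integral of $(vv')^{-1-\gamma_0}$ over $\{v,v'\in[0,1]:v+v'\geq1\}$ is bounded
uniformly in $\gamma_0$. So, as long as $c(\ell)\geq-r_0$,
\begin{align*}
\cK c(\ell)&=T-\Psi(c(\ell))-c'(\ell)
+\int_0^\ell\big(k(c(\ell-v))-k(c(\ell))\big)|c'(v)|\,dv\\
&\leq T-\Psi(c(\ell))+K\gamma_0\varpi(\ell)^2.
\end{align*}

Suppose that $\mu(t)\leq\Phi(q)-L^{-3}$, so that $q_1=q$, and take
$\theta=L^{-3}$. By \eqref{eq:Phi},
$\Psi(c)\gtrsim(c-q)^2+\theta\gtrsim\varpi^2\geq\theta$. Fix $\gamma_0$ small,
and let $A=\lceil4/\gamma_0\rceil$. The comparison principle then applies until
$c$ reaches $-r_0$, which happens at a lag $O(L^{3/\gamma_0})\leq L^A$. This
contradicts $C\geq0$. Hence
\begin{equation}\label{eq:mu}
\mu(t)=\Phi(q_1)+O(L^{-3}).
\end{equation}
Next take $\theta=0$. By \eqref{eq:Psi}, and if $\gamma_0$ was chosen small
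enough, the principle gives $C\leq q_1+Kh$ at lags up to $4L$. Finally take
$c(\ell)=q_1-L^{-5/2}(1+\ell)$ on $[0,4L]$. By \eqref{eq:mu} and
$\Phi'(q_1)\geq0$, we have $\Psi(c)\leq KL^{-3}$. Therefore
$\cK c\geq T-\Psi(c)+L^{-5/2}\geq T+K\eta$. Altogether,
\begin{equation}\label{eq:plateau1}
|C(u,v)-q_1|\lesssim(1+|u-v|)^{-\gamma_0},\qquad u,v\in[t-2L,t+2L].
\end{equation}

\emph{Step 2: the fluctuations above the plateau come from recent noise.} Let
$s=t-L$, $Q(u,v)=\ip{Q_sx_u}{x_v}$ and $D=C-Q$. Then $0\leq Q\leq C$. For
$s\leq v\leq u$, the definition of $x$ gives
\[
D(u,v)=2T\int_s^vR(u,u')R(v,u')\,du'+\int_s^u\!\int_s^vR(u,u')R(v,v')
\big(\xi'(C)-\xi'(Q)\big)(u',v')\,dv'du'.
\]
Set $\tilde Q=1-T\chi-D$, so that $\tilde Q=Q+O(\eta)$ and $\tilde Q\leq1$. By
\eqref{eq:R}, $\frac d{du}\tilde Q(u,u)=2\partial_u\tilde Q(u,v)|_{v=u}$, and
\begin{equation}\label{eq:Qt}
\begin{split}
(\partial_u+\mu(u))\tilde Q(u,v)={}&\mu(u)-T
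-\int_v^uM(u,u')\big(1-\tilde Q(u',v)\big)du'\\
&-\int_s^v\Big(M(u,u')D(u',v)+\big(\xi'(C)-\xi'(Q)\big)(u,u')R(v,u')\Big)du'.
\end{split}
\end{equation}

We claim that $\tilde Q(u,v)<r(u):=q_1+L^{-\gamma_0/4}+2(t-u)/L$ for
$s\leq v\leq u\leq t$. If not, let $u$ be the first time at which equality holds
for some $v$, and write $r=r(u)\leq1$. Then $u-s\geq L/2$. By
\eqref{eq:plateau1}, $C(u,s)<r$ and $u-v\leq L^{1/2}$. Hence $Q(u',v)$ and
$Q(u,u')$ are at most $r+O(L^{-1/2})$ for $s\leq u'\leq u$.

Put $X(u')=C(v,u')$ and $Y(u')=\xi'(C(u,u'))$. Up to $O(L^{-1/2})$, the first
integral in \eqref{eq:Qt} is at least $(1-r)(p-Y(v))/T$. Up to the same error,
the second is at least
\[
\int_s^v\Big(M(u,u')(X-r)_+\ind\{Y>\xi'(r)\}
+R(v,u')(Y-\xi'(r))_+\ind\{X>r\}\Big)du'.
\]
By Lemma~\ref{lem:FDT}, we may replace $TM(u,\cdot)$ by $Y'$ and $TR(v,\cdot)$
by $X'$. The integrand then becomes the derivative of
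$(X-r)_+(Y-\xi'(r))_+/T$, so the integral equals $(1-r)(Y(v)-\xi'(r))_+/T$. We
conclude from \eqref{eq:Psi} that
\[
\partial_u\tilde Q(u,v)\leq-\Psi(r)+KL^{-1/2}<-2/L.
\]
This is impossible at a first crossing, whether $v<u$ or $v=u$, and the claim
follows.

Thus $x^-:=Q_sx_t$ satisfies $\|x^-\|^2\leq q_1+L^{-\gamma_0/4}$. Let $\bar x$
be the average of $x_u$ over $[s-L,s]$. By \eqref{eq:plateau1}, both
$\|\bar x\|^2$ and $\ip{x^-}{\bar x}=\ip{x_t}{\bar x}$ equal
$q_1+O(L^{-\gamma})$. Therefore $x^-=\bar x+O(L^{-\gamma})$.

\emph{Step 3: the plateau is $q$.} We have $\ip{x_u}{x^-}=C(t,u)$ for $u\leq s$,
and $\ip{x_u}{x^-}=q_1+O(L^{-\gamma})$ for $u\in[s,t]$. By \eqref{eq:x},
Lemma~\ref{lem:FDT} and \eqref{eq:mu}, up to $O(L^{-\gamma})$,
\begin{align*}
\sqrt p\,\ip{x^-}{[x^-]}&=\int_0^tR(t,u)\xi'(\ip{x_u}{x^-})\,du
=\frac{\Phi(q_1)-T}p-\frac{1-q_1^p}T+\frac{\xi'(q_1)(1-q_1)}T\\
&=E_\infty q_1^{p/2}+\frac{q_1}{pT(1-q_1)}
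\Big(T-(1-q_1)\sqrt{\xi''(q_1)}\Big)^2 .
\end{align*}
By Lemma~\ref{lem:max}, the left side is at most $E_\infty\|x^-\|^p$. So the
square is $O(L^{-\gamma})$. It follows that $q_1=q+O(L^{-\gamma})$ and that
$x^-/\|x^-\|$ is an $O(L^{-\gamma})$-maximizer. This proves \eqref{eq:plateau},
and \eqref{eq:fast} follows from \eqref{eq:FDTloc} and \eqref{eq:mu}. Applying
\eqref{eq:plateau} at the scale $L(t)\geq L$, we see that the average of $x$
over any subinterval of $[t-2L,t+2L]$ of length $L$ is
$\sqrt q\,y_t+O(L^{-\gamma})$. This gives \eqref{eq:fresh} and the assertion
about $y_t$.

For \eqref{eq:slow}, let $x^+=x_t-x^-\geq0$. We claim that for every $u$,
\[
\ip{x^+}{x_u}\lesssim L^{-\gamma}+(1+|t-u|)^{-\gamma}.
\]
For $u\leq t-L$ the left side vanishes, and for $|u-t|\leq L$ we use
\eqref{eq:plateau}. For $u\geq t+L$, Lemma~\ref{lem:FDT} and $R\geq0$ give
$C(u,t)\leq C(u,u')+K\eta$ for all $u'\in[t,t+L]$, and we average over $u'$.
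Averaging the claim over $u$ now yields
$0\leq\ip{x^+}{P_ny_v}\leq\ip{x^+}{y_v}\lesssim L^{-\gamma}$. \qed

\subsection{Upper bounds on the response}\label{sec:mass}

Fix a large $t_0$. For $t\geq t_0$, define a measure on $[t_0,t]$ and its total
mass by
\[
\rho_t(du)=\chi_0^{-1}R(t,u)\,du,\qquad\mm(t)=\rho_t([t_0,t]).
\]
In this section and the next, all times lie in a finite interval $[t_0,t_1]$ on
which we assume that
\begin{equation}\label{eq:boot}
\mm(t)\leq2d .
\end{equation}
This assumption is removed in Section~\ref{sec:pfmain}. No constant will depend
on $t_0$ or $t_1$.

Let $\eps>0$ be small, and set
\[
w=\eps^5,\qquad\tau=w^4 .
\]
Let $L\geq\eps^{-K_0}$, where $K_0=K_0(p,T)$ is large enough for the finitely
many estimates below. \emph{Good} and \emph{bad} refer to this $L$. A quantity
is \emph{negligible} if it is $O(L^{-\gamma}\eps^{-K})$. We write $\approx$ and
$\lessapprox$ for equality and inequality up to a negligible term. A
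\emph{site} is a vector $z=\hat y_v(r)$ with $r\in[\tau^2,1]$, and it is good if
$v$ is good. A good site is a $\delta$-maximizer with negligible $\delta$, and
\eqref{eq:slow} applies to its truncations up to negligible errors.

For good $t$, let $\ro_t$ be the restriction of $\rho_t$ to the good times
$u\leq t-L$. In an integral with respect to $\ro_t$, the letters $(a,b)$ denote
the coordinates of $y_u$ relative to $y_t$.

\begin{lem}\label{lem:mass}
Let $t$ be good.
\begin{enumerate}
\item For every interval $I\subset[\tau^3,1]$,
\begin{equation}\label{eq:density}
\int b^d\,\ind\{a\in I\}\,d\ro_t\lessapprox\kappa|I|.
\end{equation}
\item Let $z$ be a good site, and let $(\alpha,\beta)$ be the coordinates of
$y_t$ relative to $z$. Then
\begin{equation}\label{eq:diffuse}
\int\ip{x_u}{z-z(\alpha)}\,\rho_t(du)\approx0.
\end{equation}
If $\alpha\beta\geq\tau^2$, then for $u$ outside a set of negligible
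$\ro_t$-measure, and for all $r$,
\begin{equation}\label{eq:compose}
\ip{y_u}{z(r)}\approx\alpha'\beta'\min\Big\{1,\frac{r^2}{\alpha'^2}\Big\},
\qquad(\alpha',\beta')=
\begin{cases}(\alpha a/\beta,\;b)&\text{if }a\leq\beta,\\
(\alpha,\;\beta b/a)&\text{if }a>\beta.\end{cases}
\end{equation}
\end{enumerate}
\end{lem}

By part (1) and the layer cake formula,
$\int b^dF(a)\,d\ro_t\lessapprox\kappa\int F$ for any $F\geq0$ supported in
$[\tau^3,1]$ whose supremum and total variation are at most $\eps^{-K}$. In part
(2), if $\alpha'\beta'\geq\tau^2/2$, then $(\alpha',\beta')$ differs negligibly
from the coordinates of $y_u$ relative to $z$, by the remark after
\eqref{eq:common}.

\begin{proof}
Let $\zeta_1,\dots,\zeta_d$ be truncations of $y=y_t$, and let
$Z=[\zeta_1,\dots,\zeta_d]$. By \eqref{eq:fresh}, $(1-Q_{t-L})Z=O(L^{-\gamma})$,
and so $\ip{x_t}Z=\sqrt q\ip yZ+O(L^{-\gamma})$. Expand the left side by
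\eqref{eq:x} and the right side by \eqref{eq:stat2}. By \eqref{eq:fast},
\eqref{eq:slow} and $\chi_0^{-1}=\sqrt{pd}\,q^{\kappa/2}$, the contribution of
$[t-L,t]$ cancels that of $[y]$. We are left with
\begin{equation}\label{eq:moments}
\frac1{\chi_0}\int_0^{t-L}R(t,u)\prod_i\frac{\ip{x_u}{\zeta_i}}{\sqrt q}\,du
=\kappa\int_0^1\prod_i\ip{\hat y(a)}{\zeta_i}\,da+O(L^{-\gamma}).
\end{equation}

Any $C^2$ function $h$ on $[0,1]$ with $h(0)=0$ is a signed mixture of the
functions $\min(\cdot,r^2)$, of total weight $O(\|h\|_{C^2})$. Let $\zeta$ be
the corresponding mixture of the vectors $y(r)$. By multilinearity we may take
$\zeta_1=\zeta_2=\zeta$ and $\zeta_i=y$ for $i>2$ in \eqref{eq:moments}, at the
cost of a factor $\|h\|_{C^2}^2$ in the error. The integrand on the left is then
nonnegative for \emph{every} $u$, so we may discard all times outside the
support of $\ro_t$. For the remaining times, \eqref{eq:slow} and \eqref{eq:two}
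give $\ip{x_u}\zeta/\sqrt q=(b/a)h(a^2)$, up to $O(L^{-\gamma}\|h\|_{C^2})$.
Using \eqref{eq:boot}, we obtain
\[
\int b^da^{d-4}h(a^2)^2\,d\ro_t\leq\kappa\int_0^1a^{d-4}h(a^2)^2\,da
+KL^{-\gamma}\|h\|_{C^2}^2 .
\]
Choose $h$ so that $a^{d-4}h(a^2)^2$ is a majorant of $\ind_I$, smoothed at a
scale equal to a small power of $1/L$. This proves \eqref{eq:density}.

By \eqref{eq:slow} and \eqref{eq:two}, $\ip{x_t}{z-z(\alpha)}\approx0$. Now
\eqref{eq:tip} and the inequality $X^d-Y^d\geq(X-Y)^d$, for $X\geq Y\geq0$, show
that $\int\ip{x_u}{z-z(\alpha)}^d\rho_t(du)\approx0$. H\"older's inequality and
\eqref{eq:boot} give \eqref{eq:diffuse}. By Markov's inequality, outside a set
of negligible measure we have
$\ip{y_u}{z(r)}\approx\ip{y_u}{z(r\wedge\alpha)}$ for all $r$. By
\eqref{eq:common},
$z(r\wedge\alpha)\approx(\alpha/\beta)\,y_t(\beta(r\wedge\alpha)/\alpha)$. An
application of \eqref{eq:two} to $y_t$ and $y_u$ gives \eqref{eq:compose}.
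\end{proof}

\subsection{Side branches}\label{sec:branches}

We now show that $b$ is close to $1$ under $\ro_t$. Let $r_i=\sqrt{1-iw}$ for
$i=1,2,3$. For a site $z$, define
\[
\varphi_z(y)=\frac2{\kappa w^2}\Big(\ip y{2z(r_2)-z(r_1)-z(r_3)}\,
\ip yz^\kappa\,\big(1-\ip yz\big)\Big)_+,\qquad
f_z(t)=\int\varphi_z\Big(\frac{x_u}{\sqrt q}\Big)\rho_t(du).
\]
If $z$ and $u$ are good and $y_u$ has coordinates $(\alpha,\beta)$ relative to
$z$, then
\begin{equation}\label{eq:phi}
\varphi_z(x_u/\sqrt q)\approx\kappa^{-1}\omega(\alpha)\beta^d(1-\alpha\beta).
\end{equation}
Here $\omega(\alpha)=2\alpha^{\kappa-1}\psi(\alpha^2)$, and $\psi$ is the
symmetric triangular probability density on $[1-3w,1-w]$. So $\omega$ is
supported in $[1-2w,1-w/2]$, it is at most $K/w$, and $\int\omega=1+O(w)$. Thus
$f_z$ measures the response to side branches that start just before $z$. Let
\[
\cB(\eps)=\big\{z=\hat y_v(r):\ v\in[t_0,t_1],\ r\in[\tau^2,1],\
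f_z(v)>\eps r+\tau\big\}.
\]
This set does not depend on $L$. For each of its points we fix a pair $(v,r)$ as
in the definition.

\begin{prop}\label{prop:empty}
For every small $\eps$, if $t_0$ is large enough and \eqref{eq:boot} holds on
$[t_0,t_1]$, then $\cB(\eps)$ is empty.
\end{prop}

We first note what it means for sites to lie outside $\cB(\eps)$. For good $v$
and $z=\hat y_v(r)$, \eqref{eq:phi} and $\varphi_z\geq0$ give
$\int\omega(a/r)b^d(1-b)\,d\ro_v\lessapprox\kappa f_z(v)$. Suppose that
$\hat y_v(r)\notin\cB(\eps)$ for all $r\in[\underline r,1]$, where
$\underline r\geq\tau^2$. Integrating against $r^{j-1}dr$, we get, for
$j=\pm d$,
\begin{equation}\label{eq:integrated}
\int a^jb^d(1-b)\ind\{\underline r\leq a\leq1-2w\}\,d\ro_v
\lessapprox2\kappa\int_{\underline r}^1(\eps r+\tau)r^{j-1}\,dr .
\end{equation}

Fix $\gamma_1=\gamma_1(p,T)\in(0,\frac14)$ so that the error in \eqref{eq:two},
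for two good sites, is at most $L^{-3\gamma_1}$. Call a site $z$ \emph{clean} if
it is good and
\[
\ip{x_u}{z-z(r_3)}\leq L^{-\gamma_1}\qquad\text{for all bad }u\in[t_0,t_1].
\]
The proof of Proposition~\ref{prop:empty} rests on two lemmas, proved below. We
say that a set is $\vartheta$-separated if its points are at distance at least
$\vartheta$ from each other.

\begin{lem}\label{lem:unclean}
An $\eps^2$-separated set of sites contains at most $L^K$ sites that are not
clean. It contains none if there are no bad times in $[t_0,t_1]$.
\end{lem}

\begin{lem}\label{lem:spread}
Let $\eps'=\eps/(48\kappa)$, and let $\cB(\eps')$ be covered by finitely many
balls of radius $\eps'^2$. If $z\in\cB(\eps)$ is clean, then at least
$L^\gamma\eps^K$ of these balls contain a good site $z'$ such that
\begin{equation}\label{eq:ancestor}
\|z-\hat z'(r)\|\lesssim\sqrt w\qquad\text{for some }r\in[w^3,1-\eps^3/2].
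\end{equation}
\end{lem}

We will also use the following count. Since
$\|P_ny-P_{n'}y\|^2=|m_n-m_{n'}|$, for any unit vector $y$,
\begin{equation}\label{eq:ray}
\text{an $\tfrac12\eps^2$-separated subset of }\{\hat y(r):r\geq\tau^2\}
\text{ has at most $\eps^{-K}$ points.}
\end{equation}

\subsubsection{Proof of Proposition~\ref{prop:empty}}

Let $n(\eps)$ be the largest size of an $\eps^2$-separated subset of
$\cB(\eps)$. Only finitely many vectors $y_v$ occur for $v\leq t_1$. Hence, by
\eqref{eq:ray},
\begin{equation}\label{eq:poly}
n(\eps)\leq K_{t_1}\eps^{-K}\qquad\text{for all small }\eps,
\end{equation}
with $K_{t_1}<\infty$ independent of $\eps$.

Cover $\cB(\eps')$ by $n(\eps')$ balls of radius $\eps'^2$. Say that a clean
$z\in\cB(\eps)$ \emph{uses} a ball if the ball contains a good site $z'$
satisfying \eqref{eq:ancestor}. Two good sites $z',z''$ in the same ball have
relative coordinates at least $1-K\eps^4>1-\eps^3/2$. By \eqref{eq:common}, the
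vector $\hat z'(r)$ in \eqref{eq:ancestor} is therefore negligibly close to an
ancestor $\hat z''(r'')$ with $r''\geq\tau^2$. As $\sqrt w\ll\eps^2$,
\eqref{eq:ray} shows that each ball is used by at most $\eps^{-K}$ points of an
$\eps^2$-separated set. We count the pairs formed by a point and a ball that it
uses. By Lemmas~\ref{lem:unclean} and~\ref{lem:spread}, for some $K_1$ and all
$L\geq\eps^{-K_0}$,
\begin{equation}\label{eq:recursion}
n(\eps')\geq L^\gamma\big(n(\eps)-L^{K_1}\big).
\end{equation}
The term $L^{K_1}$ is absent if all times after $t_0$ are $L$-good.

Let $\eps_j=(48\kappa)^{-j}\eps$ and $n_j=n(\eps_j)$, and suppose that
$n_0\geq1$. Fix a large $K_2=K_2(p,T)$. If $t_0$ is large enough in terms of
$\eps$, then \eqref{eq:recursion} without the term $L^{K_1}$ gives
$n_1\geq\eps_1^{-K_2}$. Whenever $n_j\geq\eps_j^{-K_2}$, we may apply
\eqref{eq:recursion} to $\eps_j$ with $L=\lfloor(n_j/2)^{1/K_1}\rfloor$. This
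gives $n_{j+1}\geq n_j^{1+\gamma}\geq\eps_{j+1}^{-K_2}$. So $n_j$ grows doubly
exponentially in $j$, contrary to \eqref{eq:poly}. \qed

\subsubsection{Proof of Lemma~\ref{lem:unclean}}

The second assertion is immediate. If $v$ is bad, then $L(v)<L$, so $y_v$ takes
at most $KL^{4A+1}$ values. By \eqref{eq:ray}, at most $L^K$ of the given sites
are not good.

Let $z,\tilde z$ be good sites at distance at least $\eps^2$. Since
$w\ll\eps^4$, one of their relative coordinates is at most $r_3$. By
\eqref{eq:two} and positivity, the vectors $z-z(r_3)$ and
$\tilde z-\tilde z(r_3)$ then have inner product at most $2L^{-3\gamma_1}$. If
$n$ such vectors each have inner product at least $L^{-\gamma_1}/2$ with one
unit vector, then $n^2L^{-2\gamma_1}/4\leq n+2n^2L^{-3\gamma_1}$, and so
$n\lesssim L^{2\gamma_1}$. Finally, since $\|x_u-x_v\|^2\lesssim|u-v|$, the set
$\{x_u:u\text{ bad}\}$ has an $L^{-\gamma_1}/2$-net of size at most $L^K$. \qed

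\subsubsection{Proof of Lemma~\ref{lem:spread}}

Write $f=f_z$. For a good time $u$, the coordinates of $u$ will mean those of
$y_u$ relative to $z$.

\emph{Step 1: bounds on $f$.} For $y\geq0$ of bounded norm,
$\varphi_z(y)\lesssim w^{-2}(\ip yz^d-\ip y{z(r_3)}^d)$. Hence \eqref{eq:tip}
gives
\[
f(u)\lessapprox Kw^{-2}\ip{x_u}{z-z(r_3)}.
\]
As $z$ is clean, both $f(u)$ and $\varphi_z(x_u/\sqrt q)$ are negligible for bad
$u$. Call a good time $u$ \emph{remote} if $\ip{y_u}z\leq2\tau^2$. For such
times, $f(u)\lesssim\tau^2w^{-2}$.

Let $u$ be good, with coordinates $(\alpha,\beta)$ satisfying
$\alpha\beta\geq\tau^2$. We split the integral defining $f(u)$ at $u-L$, and use
\eqref{eq:fast}, \eqref{eq:compose} and \eqref{eq:phi}. This gives
\begin{equation}\label{eq:f}
\begin{split}
\kappa f(u)\lessapprox{}&\omega(\alpha)\Big[\beta^d(1-\alpha\beta)
+\int_{a>\beta}\Big(\frac{\beta b}a\Big)^d\Big(1-\frac{\alpha\beta b}a\Big)
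d\ro_u\Big]\\
&+\int_{a\leq\beta}\omega\Big(\frac{\alpha a}\beta\Big)b^d
\Big(1-\frac{\alpha ab}\beta\Big)d\ro_u .
\end{split}
\end{equation}
If $\alpha\geq1-w/2$, the first line vanishes and \eqref{eq:f} holds with
$\approx$. By \eqref{eq:density}, the second line is at most $2\kappa\beta$, and
it vanishes if $\alpha<1-2w$. In the first line we use
$1-\alpha\beta b/a\leq(1-\alpha)+(1-\beta/a)+(1-b)$, then \eqref{eq:density},
and the identity
\[
\beta^d(1-\beta)+\kappa\int_\beta^1\Big(\frac\beta a\Big)^d
\Big(1-\frac\beta a\Big)da=\beta\,\frac{1-\beta^d}d .
\]
We arrive at
\begin{equation}\label{eq:fbound}
f(u)\lessapprox\frac{\omega(\alpha)\beta}\kappa
\Big[\frac{1-\beta^d}d+S(u,\beta)+Kw\Big]+2\beta\,\ind\{\alpha\geq1-2w\},
\end{equation}
where
\[
S(u,\beta)=\beta^\kappa\int_{a>\beta}a^{-d}b^d(1-b)\,d\ro_u\lessapprox1.
\]
The term $S$ accounts for the side branches of the branch on which $y_u$ lies. A
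negligible change in $(\alpha,\beta)$ changes the right side of \eqref{eq:f}
negligibly. So \eqref{eq:fbound} also holds for the approximate coordinates
given by \eqref{eq:compose}.

\emph{Step 2: a maximum principle.} Let $\tau_1=\tau/(4d)$ and
$G=f-\tau_1\mm$. Let $\mathcal T$ be the set of good times whose coordinates
satisfy $\alpha\geq1-w/2$ and $\alpha\beta\geq\tau^2$. Define
\[
H=\sup_{u\in\mathcal T}\Big(\frac{G(u)}\beta-\frac{40(1-\alpha)}w\Big).
\]
If $z=\hat y_v(r)$ as in the definition of $\cB(\eps)$, then $v$ is not remote,
its coordinates are $\approx(1,r)$, and $G(v)\geq\eps r$. Hence $H\geq\eps/2$.

Choose $t\in\mathcal T$, with coordinates $(\alpha_0,\beta_0)$, that attains the
supremum up to $1/L$. Put $H_0=H+40(1-\alpha_0)/w$, so that
$G(t)\approx\beta_0H_0$. Since $f(t)$ is not negligible, \eqref{eq:f} forces
$t\geq t_0+L$, and so $\mm(t)\geq1/2$. Since $f(t)\lessapprox2\beta_0$, we get
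\[
H_0\leq3,\qquad1-\alpha_0\leq w/10,\qquad\beta_0\gtrsim\tau .
\]
Thus $t$ is well inside $\mathcal T$. Each $u\in[t-L,t]$ is either bad, or
belongs to $\mathcal T$ and has nearly the same coordinates as $t$. In both
cases $G(u)\lessapprox G(t)$.

We may also assume that $G'(t)\geq-L^{-1/2}$. Indeed, replace $t$ by a maximizer
of $G(u)+L^{-1/2}u$ over $[t-L,t]$. Since $|G|\lesssim w^{-2}$, this is not the
left endpoint. It has a value of $G$ at least as large, so it is good and
attains the supremum up to a negligible error, and the previous paragraph
applies to it.

By \eqref{eq:duhamel},
$\chi_0\cA_{t_0}G(t)=\varphi_z(x_t/\sqrt q)-\tau_1\approx-\tau_1$. We bound the
part of the memory term coming from $[t-L,t]$ by \eqref{eq:fast}. For the
earlier good times we use \eqref{eq:old} and
$\chi_0M(t,u)\,du=(C(t,u)/q)^\kappa\rho_t(du)$. The bad times contribute at most
a negligible amount. Therefore
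\begin{equation}\label{eq:G}
\beta_0H_0\lessapprox-\tau_1+\int(ab)^\kappa G(u)\,\ro_t(du).
\end{equation}

The remote times contribute at most $K\tau^2w^{-2}\leq\tau_1/2$ to this
integral. For the other times we read the coordinates from \eqref{eq:compose}.
If $a>\beta_0$, then $u\in\mathcal T$ and $G(u)\lessapprox H_0\beta_0b/a$. By
\eqref{eq:density}, these times contribute at most
$\beta_0H_0(1-\beta_0^\kappa)$, up to a negligible term. If $a\leq\beta_0$, the
coordinates of $u$ are $\approx(a/r_*,b)$, where $r_*=\beta_0/\alpha_0$. For
these times we use $G\leq f$, \eqref{eq:fbound} and
$(ab)^\kappa\leq\beta_0^\kappa b^\kappa$. Define
\[
\nu(du)=\frac{\omega(a/r_*)}{\kappa r_*}\,b^d\,\ro_t(du),\qquad
h=\int(1-b)\,d\nu .
\]
By \eqref{eq:density}, $\nu$ has mass at most $1+Kw$, and the last term of
\eqref{eq:fbound} contributes at most $Kw\beta_0^d$. By \eqref{eq:boot},
$\nu(b<w^3)\lesssim w^{3d}/(w\tau)\leq w$. After cancelling the terms
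$\beta_0H_0$ in \eqref{eq:G} and dividing by $\beta_0^d$, we obtain
\[
H_0\leq\int\frac{1-b^d}d\,d\nu+\int_{b\geq w^3}S(u,b)\,d\nu+Kw
-\frac{\tau_1}{2\beta_0^d}.
\]

Since $d\geq2$, we have $(1-b^d)/d\leq(1-b)-(1-b)^2/2$. By the Cauchy--Schwarz
inequality, the first integral is therefore at most $h-h^2/3$. On the other
hand, \eqref{eq:f} gives $r_*h\lessapprox f(t)\leq r_*(h+Kw)$, and hence
\[
H_0-Kw\leq h\lessapprox H_0+2d\tau_1/\beta_0 .
\]
In particular $h\geq\eps/3$. The function $2d/\beta-1/(2\beta^d)$ is bounded
above on $(0,1]$, and $w\ll\eps^2$. Combining the last two displays, we conclude
that
\begin{equation}\label{eq:gain}
\int_{b\geq w^3}S(u,b)\,\nu(du)\geq\frac{h^2}4\geq\frac{\eps h}{12}.
\end{equation}

\emph{Step 3: the branches contain points of $\cB(\eps')$.} Let $\mathcal U$ be
the set of times $u$ in the support of $\nu$ such that $b\geq w^3$ and
$\hat y_u(r)\in\cB(\eps')$ for some $r\in[(1+\eps^3)b,1]$. Suppose that
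$b\geq w^3$ and $u\notin\mathcal U$. To bound $S(u,b)$, apply
\eqref{eq:integrated} with $\eps'$ in place of $\eps$, with $j=-d$ and with
$\underline r=(1+\eps^3)b$. The two end intervals that it omits are bounded by
\eqref{eq:density}. This gives
\[
S(u,b)\leq2\eps'(1-b^\kappa)+K\tau/b+K\eps^3\leq\frac\eps{24}(1-b)+K\eps^3 .
\]
Comparing with \eqref{eq:gain} yields $\nu(\mathcal U)\gtrsim\eps^2$, and hence
$\rho_t(\mathcal U)\geq\eps^K$.

For $u\in\mathcal U$, choose such a point
$z_u'=\hat y_u(r_u)\in\cB(\eps')$. It is a good site. Its ancestor
$\hat z_u'(b/r_u)\approx\hat y_u(b)\approx\hat y_t(a)$ is within $K\sqrt w$ of
$z$, because $a/r_*\in[1-2w,1]$. So $z_u'$ satisfies \eqref{eq:ancestor}.

\emph{Step 4: these points are spread over many balls.} Fix a ball that contains
$z'=z_{u_1}'$ for some $u_1\in\mathcal U$. Let $(\alpha_1,\beta_1)$ be the
coordinates of $y_t$ relative to $z'$, and let $\zeta=z'-z'(\alpha_1)\geq0$. By
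\eqref{eq:two}, $\ip{y_t}{z'-z'(b(u_1)/r_{u_1})}\approx0$, while
$\ip{y_t}{z'}\geq\eps^K$. Hence $\alpha_1\lessapprox1/(1+\eps^3)$, and
$\|\zeta\|^2\geq\eps^3$. If $z_u'$ lies in the same ball, then
\[
\ip{z_u'}\zeta\geq\|\zeta\|^2-2\eps'^2\|\zeta\|\geq\eps^3/2 .
\]
Since $y_u\geq w^3z_u'$ pointwise, \eqref{eq:slow} gives
$\ip{x_u}\zeta\gtrsim w^3\eps^3$. By \eqref{eq:diffuse}, the set of such times
$u$ has negligible $\rho_t$-measure. As $\rho_t(\mathcal U)\geq\eps^K$, the
points $z_u'$ meet at least $L^\gamma\eps^K$ balls. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}

Fix a small $\eps$, and take $L$ so large that negligible terms are smaller than
$\eps$. Choose $t_0$ so large that Proposition~\ref{prop:empty} applies and all
later times are $L$-good.

Suppose that \eqref{eq:boot} holds on $[t_0,t_1]$, and let $t\in[t_0,t_1]$.
Write $c=ab$. By Proposition~\ref{prop:empty} and \eqref{eq:integrated} with
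$j=d$, and by \eqref{eq:density} for $a>1-2w$, we have
$\int c^d(1-b)\,d\ro_t\lesssim\eps$. H\"older's inequality then gives
\begin{equation}\label{eq:nobranch}
\int c\,(1-b)\,d\ro_t\lesssim\eps^{1/d}.
\end{equation}
By \eqref{eq:density}, it follows that
\[
\int c^\kappa d\ro_t\leq\int a^\kappa b^d\,d\ro_t+K\eps^{1/d}
\leq\frac\kappa d+K\eps^{1/d}.
\]
Together with \eqref{eq:fast} and \eqref{eq:old}, this shows that
$\chi_0\int_{t_0}^tM(t,u)\,du\leq\chi_0\mu(t)-1/d+K\eps^{1/d}$. Recall that
$\chi_0\cA_{t_0}\mm=1$ and $\mm(t_0)=0$. If $t$ is the first time at which $\mm$
reaches a level $\Lambda\leq2d$, then
\[
0\leq\chi_0\mm'(t)\leq1-\Lambda\big(1/d-K\eps^{1/d}\big).
\]
So the level $2d$ is never reached. Hence \eqref{eq:boot} and
\eqref{eq:nobranch} hold for all $t\geq t_0$, and
\begin{equation}\label{eq:total}
\mm(t)\leq d+K\eps^{1/d},\qquad t\geq t_0 .
\end{equation}

The times before $t_0$ are forgotten. Indeed, $x_0$ is the indicator of $*$, so
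$C(u,0)=R(u,0)\geq e^{-Ku}$ and $[x_0]=P_1Q_0[x_0]$. By \eqref{eq:x},
\eqref{eq:fresh} at the scale $L(t)$, and Lemma~\ref{lem:max},
\begin{equation}\label{eq:forget}
e^{-Kt_0}\int_0^{t_0}R(t,u)\,du\leq\ip{x_t}{[x_0]}
\leq\|P_1y_t\|+KL(t)^{-\gamma}\xrightarrow[t\to\infty]{}0.
\end{equation}

Take any sequence of times $t\to\infty$. Along it, let $\eps\to0$ and
$L,t_0\to\infty$ so slowly that the estimates above apply and
$\int_0^{t_0}R(t,u)\,du\to0$. Let $\lambda$ be a weak limit point of the image
of $\ro_t$ under $u\mapsto c$. By \eqref{eq:total} and \eqref{eq:fast}, its
total mass is at most $d-1=\kappa$. By \eqref{eq:density} and
\eqref{eq:nobranch}, $\lambda\leq\kappa\,dc$ on $(0,1]$. By \eqref{eq:moments}
with all $\zeta_i=y_t$,
\[
\int c^d\,d\lambda=\kappa\int_0^1c^d\,dc .
\]
The last two facts force $\lambda=\kappa\,dc$ on $(0,1]$, and the first then
excludes an atom at $0$. By \eqref{eq:old},
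\[
\int_0^{t-L}g(C(t,u))R(t,u)\,du\longrightarrow\kappa\chi_0\int_0^1g(qc)\,dc
=\frac1{\Teff}\int_0^qg .
\]
By Lemma~\ref{lem:FDT} and \eqref{eq:plateau}, the integral over $[t-L,t]$ tends
to $T^{-1}\int_q^1g$. This proves \eqref{eq:main}.

It remains to prove \eqref{eq:product}. Fix $\eps$, $L$ and $t_0$ as at the
start of this section. By \eqref{eq:main}, $\sup_t\int_0^tR(t,u)\,du<\infty$.
Also, \eqref{eq:forget} holds for any fixed time in place of $t_0$. So we may
restrict the double integral to $u,s\geq t_0$. Let $(a,b)$ be the coordinates of
$y_u$ relative to $y_t$, and let $(a',b')$ be those of $y_s$ relative to $y_u$.
By \eqref{eq:main} and \eqref{eq:nobranch}, we have $a,a'\geq\eps^{1/(4d)}$ and
$b,b'\geq1-\eps^{1/(2d)}$, outside a set of pairs $(u,s)$ whose weight is
$O(\eps^\gamma)$ for large $t$. For the remaining pairs,
$y_s=y_u(a')/a'+O(\eps^\gamma)$. Hence, by \eqref{eq:two},
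\[
\ip{y_t}{y_s}=\frac{ab}{a'}\min\Big\{1,\frac{a'^2}{b^2}\Big\}+O(\eps^\gamma)
=aa'+O(\eps^\gamma).
\]
By \eqref{eq:old}, the upper limit in \eqref{eq:product} is $O(\eps^\gamma)$ for
all large $L$. Letting $\eps\to0$ completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor:main}}\label{sec:pfcor}

By \eqref{eq:main}, the image of $R(t,u)\,du$ under $C(t,\cdot)$ converges
weakly to a finite measure without atoms. Its tail functions therefore converge
uniformly. At $r=0$ the limit is $(1-q)/T+q/\Teff=(p-1)(1-q)/T$. \qed

\appendix
\section{Entropy production}\label{sec:entropy}

In this appendix we prove Lemma~\ref{lem:FDT}, following the idea of
\cite{CDK}. Condition on $H_N$. The generator
$\mathcal L=T\Delta-\nabla H_N\cdot\nabla$ of \eqref{eq:SDE} is symmetric with
respect to the Gibbs measure $\pi\propto e^{-H_N/T}d\bs$, where $d\bs$ is the
uniform probability measure. Let $f_u$ be the density of the law of $\bs_u$ with
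respect to $\pi$. Then $\partial_uf_u=\mathcal Lf_u$, and
\[
\frac d{du}\int f_u\log f_u\,d\pi=-T\int\frac{|\nabla f_u|^2}{f_u}\,d\pi .
\]
By Jensen's inequality, the initial relative entropy has expectation
$\E\log\int e^{-H_N/T}d\bs\leq N/(2T^2)$. Hence the measure
\[
\cI_N(du)=\frac1N\,\E\int\frac{|\nabla f_u|^2}{f_u}\,d\pi\,du
\]
has mass at most $1/(2T^3)$. Let $\cI$ be a vague limit point of $\cI_N$.

Fix $t$, and let $g_u=e^{(t-u)\mathcal L}\bs$. This is a vector-valued function
with $\|g_u\|\leq\sqrt N$. We have
$\E[\bs_t\cdot\bs_u\mid H_N]=\int f_u\,\bs\cdot g_u\,d\pi$, and integration by
parts gives
\[
\frac d{du}\int f_u\,\bs\cdot g_u\,d\pi
=T\sum_i\int f_u\,\nabla\sigma_i\cdot\nabla g_{u,i}\,d\pi
-T\int g_u\cdot\nabla f_u\,d\pi .
\]
The process $g_{u,i}(\bs_u)$ is a martingale with differential
$\sqrt{2T}\,\nabla g_{u,i}\cdot d\mathbf B_u$ and terminal value $\sigma_{t,i}$.
So the integral over $[s,s']$ of the first term on the right equals
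$\sqrt{T/2}\,\E[\bs_t\cdot(\mathbf B_{s'}-\mathbf B_s)\mid H_N]$. By the
Cauchy--Schwarz inequality, the integral of the second term has expected
absolute value at most $TN((s'-s)\,\cI_N([s,s']))^{1/2}$. Similarly,
\[
\frac d{du}\int H_Nf_u\,d\pi=-T\int\nabla H_N\cdot\nabla f_u\,d\pi ,
\]
and we use the standard bound $\E\max\|\nabla H_N\|^2\lesssim N$. The random
variables in \eqref{eq:limit} are bounded in $L^2$, so their expectations
converge. Letting $N\to\infty$, we obtain
\[
\Big|C(t,s')-C(t,s)-T\int_s^{s'}R(t,u)\,du\Big|+|E(s')-E(s)|
\lesssim\big((s'-s)\,\cI([s,s'])\big)^{1/2}.
\]
Sum this bound over finite families of non-overlapping subintervals and apply
the Cauchy--Schwarz inequality. It follows that $C(t,\cdot)$ is absolutely
continuous on $[0,t]$, and that the bound holds for the total variation, as
stated in the lemma. \qed

\end{document}
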